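\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\Lip}{\operatorname{Lip}_1}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\G}{\Gamma}

\begin{document}

\title{The sources for which Monge's problem is solvable}
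\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Monge transport problem, Transport rays, Singular measures, Gaussian multiplicative chaos}
\subjclass[2020]{49Q22 (28A75, 60G57)}

\begin{abstract}
We characterize the probability measures on a complete separable metric space from which Monge's problem with the distance cost can be solved for every target. They are the measures that give no mass to the initial points of the transport rays of any 1-Lipschitz function. In $\R^n$ we deduce a covering criterion which holds for all norms and applies to singular measures. For the Euclidean distance, Gaussian multiplicative chaos is such a source exactly when its dimension exceeds $n-1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d)$ be a complete separable metric space and let $\p_1(X)$ be the set of Borel probability measures on $X$ with finite first moment. Given $\mu,\nu\in\p_1(X)$, Monge's problem asks for a Borel map $T:X\to X$ which minimizes
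\[
\int_X d(x,T(x))\,d\mu(x)
\]
under the constraint $T_\sharp\mu=\nu$. This integral is never smaller than the Wasserstein distance $W_1(\mu,\nu)$, and its infimum equals $W_1(\mu,\nu)$ when $\mu$ has no atoms \cite{pratelli}. We call $\mu$ a \emph{Monge source} if, for every $\nu\in\p_1(X)$, the value $W_1(\mu,\nu)$ is attained by some such map $T$.

The purpose of this paper is to determine all Monge sources. For a 1-Lipschitz function $u:X\to\R$, say that $y$ is a \emph{successor} of $x$ if $y\neq x$ and $u(x)-u(y)=d(x,y)$. Let $I(u)$ be the set of points which have a successor but are the successor of no point. In a geodesic space these are the initial points of the transport rays of $u$.

\begin{thm}\label{thmA}
Let $(X,d)$ be a complete separable metric space. A measure $\mu\in\p_1(X)$ is a Monge source if and only if $\mu(I(u))=0$ for every 1-Lipschitz function $u:X\to\R$.
\end{thm}

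Geodesics are allowed to branch, and need not even exist. One consequence is that being a Monge source depends only on the null sets of $\mu$.

In $\R^n$, $n\geq2$, the condition can be tested by coverings. A \emph{tube of radius $\delta$} is the open Euclidean $\delta$-neighborhood of a segment, possibly reduced to a point. For $E\subset\R^n$ we set
\[
\T_\ell(E):=\inf\Big\{\sum_i\delta_i^{n-1};\ E\subset\bigcup_iV_i,\ V_i\text{ a tube of radius }\delta_i,\ \diam V_i\leq\ell\Big\}
\]
and $\T(E):=\lim_{\ell\downarrow0}\T_\ell(E)$. With balls in place of tubes, this would be a multiple of the Hausdorff measure $\Ha^{n-1}$. With infinitely long tubes, it would be the quantity which defines the tube-null sets of \cite{csv}.

\begin{thm}\label{thmB}
Let $n\geq2$ and $\mu\in\p_1(\R^n)$.

(i) If $\mu(E)=0$ for every compact set $E$ with $\T(E)<\infty$, then $\mu$ is a Monge source for every norm on $\R^n$. This is the case if there is a nondecreasing function $\omega$ with $\omega(0+)=0$ such that $\mu(V)\leq\omega(\diam V)\,\delta^{n-1}$ for all $\delta>0$ and all tubes $V$ of radius $\delta$.

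(ii) If $\mu$ is a Monge source for some strictly convex norm, then $\mu(E)=0$ for every Borel set $E$ with $\Ha^{n-1}(E)<\infty$.
\end{thm}

For Gaussian multiplicative chaos these two conditions meet. Let $D\subset\R^n$ be a bounded domain and let $h$ be a centered Gaussian field on $D$ with covariance
\begin{equation}\label{e:cov}
-\log|x-y|+g(x,y),\qquad g\in H^s_{\rm loc}(D\times D)\text{ for some }s>n.
\end{equation}
For $0<\g<\sqrt{2n}$, the chaos $M_\g$ is the random measure obtained by renormalizing $e^{\g h}dx$. It is almost surely singular, of full support and of dimension $n-\g^2/2$, see \cite{kahane}, \cite{rv}. The planar Gaussian free field gives the Liouville measure. If $U\neq\emptyset$ is open with compact closure in $D$, we write $\mu_U:=M_\g\lfloor U/M_\g(U)$.

\begin{thm}\label{thmC}
Let $n\geq2$ and $0<\g<\sqrt{2n}$.

(i) If $\g<\sqrt2$, then almost surely every $\mu_U$ is a Monge source for every norm.

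(ii) If $\g\geq\sqrt2$, then almost surely no $\mu_U$ is a Monge source for any strictly convex norm.
\end{thm}

The exceptional event in (i) does not depend on the target, which may therefore be chosen after the field. We obtain in particular Monge sources of every dimension in $(n-1,n)$.

For the squared distance on a Riemannian manifold the corresponding question has a complete answer. Optimal plans are induced by maps for all targets exactly when $\mu$ vanishes on hypersurfaces which are locally graphs of differences of convex functions, by the work of Gangbo and McCann \cite{gm} and of Gigli \cite{gigli}. For Monge's own cost, existence theory in $\R^n$ has been developed under the assumption $\mu\ll\Leb^n$. After Sudakov \cite{sudakov}, existence was proved for Euclidean and other regular norms in \cite{eg}, \cite{cfm}, \cite{tw}, \cite{ambrosio}, \cite{ap}, for crystalline norms in \cite{akp} and for strictly convex norms in \cite{caravenna}. Arbitrary norms are treated in \cite{cdp}, \cite{caravenna2}, \cite{bd}. Ambrosio and Pratelli \cite[Theorem 8.3]{ap} showed by a counterexample that existence can fail for singular sources, and no lower bound on the dimension of $\mu$ is enough to restore it (see Section~\ref{s:remarks}).

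Existence for absolutely continuous sources is also known on Riemannian manifolds \cite{fm}, in the Heisenberg group \cite{dr}, in RCD spaces \cite{cav2}, around smooth convex obstacles \cite{cav1} and for projective metrics \cite{kobayashi}. The closest result to Theorem~\ref{thmA} is due to Bianchini and Cavalletti \cite{bc}. In a non-branching geodesic space, they solve Monge's problem when the endpoints of the rays are negligible and the conditional measures on the rays have no atoms. They derive both properties from a non-degeneracy assumption on the evolution of sets along the rays. Theorem~\ref{thmA} shows that the negligibility of initial points, required for all potentials, is by itself sufficient in every space, and that it is necessary. To our knowledge no necessary and sufficient condition was known, even in the Euclidean plane.

The proof does not decompose the space into rays. We cut the target into two pieces and select, by a secondary minimization, the part of the source that is sent to the first piece. If some points are shared between the two pieces, we look for one of them lying between another one and its destination. Exchanging their destinations then lowers the secondary cost. This kind of exchange is the last step of the method of Champion and De Pascale \cite{cdp}, see also \cite{dr}, where the required configuration is found by means of Lebesgue density points. No such tool is available here. We show instead, by duality, that if no rearrangement of the plan produces the configuration, then the potential can be perturbed so that a set of positive measure consists of initial points (Proposition~\ref{rearrange}). Repeated cutting of the target gives an optimal map. For Theorem~\ref{thmB} we replace the target by a finite set, so that the rays form disjoint cones. This is the device behind the volume estimates of \cite{bg}, \cite{caravenna}, \cite{sant}, \cite{cdp}, \cite{dr}, and we use it to produce coverings by tubes.

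Section~\ref{s:prelim} collects the facts on optimal transportation that we need and introduces thin sets. Section~\ref{s:rearr} contains the duality argument and Section~\ref{s:split} the exchange argument. Theorem~\ref{thmA} is proved in Section~\ref{s:solution}, Theorem~\ref{thmB} in Section~\ref{s:norms} and Theorem~\ref{thmC} in Section~\ref{s:gmc}. Section~\ref{s:remarks} discusses branching spaces and the gap between the two conditions of Theorem~\ref{thmB}.

\section{Preliminaries on transport plans and potentials}\label{s:prelim}

Up to Section~\ref{s:solution}, $(X,d)$ is a complete separable metric space. Measures are finite, nonnegative and Borel, and weak convergence is tested against bounded continuous functions. We refer to \cite{villani} for optimal transportation and to \cite{kechris} for analytic sets.

\subsection{Plans}
If $\alpha$ and $\beta$ have the same mass, $\Pi(\alpha,\beta)$ is the set of measures on $X\times X$ with marginals $\alpha$ and $\beta$. It is weakly compact. If $\pi_k\to\pi$ weakly in $\Pi(\alpha,\beta)$, then
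\begin{equation}\label{e:rect}
\pi_k(A\times B)\to\pi(A\times B)\qquad\text{for all Borel sets }A,B\subset X.
\end{equation}
To see this, approximate $\1_A$ in $L^1(\alpha)$ and $\1_B$ in $L^1(\beta)$ by continuous functions with values in $[0,1]$; compare \cite[Lemma 7.2]{dr}.

Let $\Lip(X)$ be the set of 1-Lipschitz functions on $X$. For $u\in\Lip(X)$ we write $x\preceq_uy$ if $u(x)-u(y)=d(x,y)$, and $x\prec_uy$ if moreover $x\neq y$. The relation $\preceq_u$ is a partial order and its graph $\G_u$ is closed. We write $\alpha\preceq_u\beta$ if some element of $\Pi(\alpha,\beta)$ is concentrated on $\G_u$. The index $u$ is dropped when no confusion can arise.

We use two classical forms of duality.

\begin{thm}\label{duality}
(i) Let $\mu,\nu\in\p_1(X)$. There exists $u\in\Lip(X)$ such that $\mu\preceq_u\nu$. For any such $u$, a plan $\pi\in\Pi(\mu,\nu)$ satisfies $\int d\,d\pi=W_1(\mu,\nu)$ if and only if it is concentrated on $\G_u$.

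(ii) Let $\lambda$ be a probability measure on a compact metric space $K$ and let $c\in C(K\times K)$. Then $\min_{\kappa\in\Pi(\lambda,\lambda)}\int c\,d\kappa$ is the supremum of $\int(\varphi+\psi)\,d\lambda$ over all $\varphi,\psi\in C(K)$ with $\varphi(w)+\psi(w')\leq c(w,w')$ on $K\times K$.
\end{thm}

\subsection{Thin sets}
The set $I(u)$ is the difference of two analytic sets, so it is universally measurable. It will be convenient to describe its compact subsets by a condition which is easier to check.

\begin{defi}
A compact set $E\subset X$ is \emph{thin} if there is $u\in\Lip(X)$ such that every point of $E$ has a successor, and no point of $E$ is a successor of a point of $E$.
\end{defi}

\begin{lem}\label{thin}
A compact set is thin if and only if it is contained in $I(v)$ for some $v\in\Lip(X)$. Consequently $\mu(I(v))=0$ for all $v\in\Lip(X)$ if and only if $\mu$ vanishes on thin sets.
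\end{lem}

\begin{proof}
A compact subset of $I(v)$ is clearly thin. Conversely let $E\neq\emptyset$ be thin for $u$, and set
\[
v(z):=\max_{x\in E}\big(u(x)-d(x,z)\big).
\]
Then $v\in\Lip(X)$, $v\leq u$, and $v=u$ on $E$. If $x\in E$ and $x\prec_uy$, then $v(y)\geq u(x)-d(x,y)=u(y)$, so $x\prec_vy$. Suppose now that $z\preceq_vx$ with $x\in E$, and let $x'\in E$ attain the maximum defining $v(z)$. Then $x'\preceq_vz\preceq_vx$. Hence $x'\preceq_ux$, so $x'=x$, and therefore $z=x$. Thus $E\subset I(v)$. The last assertion follows by inner regularity.
\end{proof}

\section{Rearrangements of a transport plan}\label{s:rearr}

In this section we show that, when the source vanishes on thin sets, a plan can always be rearranged so that part of the source lies on the way of another part.

We begin with a lemma on closed relations. It says that if no self-coupling carried by a relation charges certain pairs, then on a large set these pairs are strictly ordered by functions which are monotone along the relation. Orderings of this kind were used to study uniqueness of plans by Bianchini and Caravenna \cite{bcar}, see also \cite{bd}. What matters for us is that the functions can be taken locally constant.

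\begin{lem}\label{order}
Let $\lambda$ be a probability measure on a compact metric space $K$. Let $R\subset K\times K$ be a closed set containing the diagonal and let $S_j$, $j\geq1$, be compact subsets of $R$. Assume that $\kappa(S_j)=0$ for all $j$ and all $\kappa\in\Pi(\lambda,\lambda)$ concentrated on $R$. Then there are a compact set $K'\subset K$ with $\lambda(K')\geq1/2$ and continuous functions $g_j:K'\to\Z$ such that
\begin{equation}\label{e:order}
g_j(w')\geq g_j(w)+\1_{S_j}(w,w')\qquad\text{for all }(w,w')\in R\cap(K'\times K').
\end{equation}
\end{lem}

\begin{proof}
Fix $j$ and set $\e:=2^{-j}/6$. The continuous costs
\[
c_m:=m\dist(\cdot,R)-\big(1-m\dist(\cdot,S_j)\big)^+
\]
increase to the cost $c$ which equals $-\1_{S_j}$ on $R$ and $+\infty$ elsewhere. (The second term is $0$ if $S_j=\emptyset$.) We claim that $\min_{\Pi(\lambda,\lambda)}\int c_m\,d\kappa>-\e^2$ for some $m$. Otherwise a weak limit point $\kappa$ of minimizers satisfies $\int c_m\,d\kappa\leq-\e^2$ for every $m$. By monotone convergence, $\kappa$ is then concentrated on $R$ and $\kappa(S_j)\geq\e^2$, contrary to the assumption.

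By Theorem~\ref{duality}(ii) there are $\varphi,\psi\in C(K)$ with $\varphi(w)+\psi(w')\leq c_m(w,w')$ and $\int(\varphi+\psi)\,d\lambda\geq-\e^2$. Set $q:=-(\varphi+\psi)$. Since $c_m\leq0$ on the diagonal, $q\geq0$, and so $\lambda(\{q>\e\})\leq\e$. Moreover
\begin{equation}\label{e:phi}
\varphi(w')\geq\varphi(w)-q(w')+\1_{S_j}(w,w')\qquad\text{on }R.
\end{equation}
Averaging over $t\in[0,1]$, we find $t$ such that $\lambda(\{\dist(\varphi-t,\Z)<\e\})\leq2\e$. The set
\[
K_j:=\{q\leq\e\}\cap\{\dist(\varphi-t,\Z)\geq\e\}
\]
is compact and $\lambda(K\setminus K_j)\leq3\e=2^{-j-1}$. The integer part $g_j$ of $\varphi-t$ is continuous on $K_j$, and $\varphi-t\geq g_j+\e$ there. For $(w,w')\in R\cap(K_j\times K_j)$, inequality \eqref{e:phi} gives $\varphi(w')-t\geq g_j(w)+\1_{S_j}(w,w')$, which is \eqref{e:order}. We take $K':=\bigcap_jK_j$.
\end{proof}

The next proposition is the only place in the construction of an optimal map where the assumption on $\mu$ is used.

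\begin{prop}\label{rearrange}
Assume that $\mu$ vanishes on thin sets and let $u\in\Lip(X)$. Let $\pi\neq0$ be a measure concentrated on $\{(x,y);\,x\prec_uy\}$ whose first marginal $\alpha$ satisfies $\alpha\ll\mu$. Then there exist

(a) a measure $\pi'$ concentrated on $\G_u$ with the same marginals as $\pi$,

(b) a measure $\theta\neq0$ on $X^3$ concentrated on $\{(x,z,y);\,x\prec_uz\preceq_uy\}$,

\noindent such that the $(x,y)$-marginal of $\theta$ is at most $\pi'$ and its $z$-marginal is at most $\alpha$.
\end{prop}

\begin{proof}
Choose a compact set $K\subset\{x\prec_uy\}$ with $\pi(K)>0$. After multiplying $\pi$ by a constant we may assume that $\lambda:=\pi\lfloor K$ is a probability measure. We write $w=(x,y)$ and $w'=(x',y')$ for points of $K$ and set
\[
R:=\{(w,w');\ x\preceq_uy'\},\qquad S_j:=\{(w,w');\ x\preceq_ux',\ d(x,x')\geq1/j\}.
\]
These sets are compact, $R$ contains the diagonal, and $S_j\subset R$ by transitivity.

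Suppose that some $\kappa\in\Pi(\lambda,\lambda)$ concentrated on $R$ charges some $S_j$. Let $\pi'$ be the sum of $\pi-\lambda$ and of the image of $\kappa$ under $(w,w')\mapsto(x,y')$. Let $\theta$ be the image of $\kappa\lfloor S_j$ under $(w,w')\mapsto(x,x',y')$. These measures have all the required properties.

We show that the opposite case is impossible. In that case let $K'$ and $g_j$ be given by Lemma~\ref{order}. The function
\[
\Lambda(w,w'):=d(x,y')+u(y')-u(x)
\]
is continuous and nonnegative, and it vanishes exactly on $R$. The set of $(w,w')\in K'\times K'$ with $g_j(w')<g_j(w)$ is compact and disjoint from $R$, and $g_j$ is bounded. Hence there is $\eta_j>0$ such that
\[
\Lambda(w,w')+\eta_j\big(g_j(w')-g_j(w)\big)\geq0\qquad\text{on }K'\times K'.
\]
Define $u_j\in\Lip(X)$ by
\[
u_j(z):=\min_{w'\in K'}\big(d(z,y')+u(y')+\eta_jg_j(w')\big).
\]
Let $w=(x,y)\in K'$. By the choice of $\eta_j$, the minimum for $z=x$ is attained at $w'=w$, so that
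\begin{equation}\label{e:uj}
u_j(x)=u(x)+\eta_jg_j(w).
\end{equation}
Since also $u_j(y)\leq u(y)+\eta_jg_j(w)$, we get $x\prec_{u_j}y$.

Fix $o\in X$ and set $v:=\frac12u+\sum_{j\geq1}2^{-j-1}(u_j-u_j(o))$. The coefficients add up to $1$. So $v\in\Lip(X)$, and $\G_v$ is the intersection of $\G_u$ and of all the $\G_{u_j}$. Let $E$ be the projection of $K'$ on the first factor. It is compact, and $\alpha(E)\geq\lambda(K')>0$, so $\mu(E)>0$. Every point of $E$ has a successor for $v$. If $w,w'\in K'$ and $x\prec_vx'$, then $x\prec_ux'$, so $(w,w')\in S_j$ for some $j$. By \eqref{e:order} and \eqref{e:uj},
\[
u_j(x)-u_j(x')\leq u(x)-u(x')-\eta_j<d(x,x'),
\]
which contradicts $x\prec_vx'$. Thus $E$ is a thin set of positive $\mu$-measure, contrary to the assumption.
\end{proof}

\section{Splitting of the source}\label{s:split}

In this section $\mu\in\p_1(X)$ vanishes on thin sets and $u\in\Lip(X)$ is fixed. We prove that every partition of the target into two sets is matched by a partition of the source. We first select a fractional splitting, and show that a shared point can contribute to the first piece only by staying where it is.

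\begin{lem}\label{exchange}
Let $\alpha\leq\mu$ and assume that $\alpha\preceq\beta_0+\beta_1$, where $\beta_0$ is concentrated on a Borel set $B$. Then there is a Borel function $f:X\to[0,1]$ such that
\begin{equation}\label{e:frac}
f\alpha\preceq\beta_0,\qquad(1-f)\alpha\preceq\beta_1,
\end{equation}
and such that $\alpha(\{0<f<1\}\setminus B)=0$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the set of $f\in L^\infty(\alpha)$ with $0\leq f\leq1$ which satisfy \eqref{e:frac}. It is not empty: take a plan from $\alpha$ to $\beta_0+\beta_1$ concentrated on $\G_u$, and weight it by the density of $\beta_0$ with respect to $\beta_0+\beta_1$ in the second variable. It is weakly$^*$ compact, because the plans involved in \eqref{e:frac} form a tight family and $\G_u$ is closed. Since $u\in L^1(\alpha)$, the secondary problem
\[
\min_{f\in\mathcal A}\int_Xuf\,d\alpha
\]
has a solution $f$. Let $\pi_0\in\Pi(f\alpha,\beta_0)$ and $\pi_1\in\Pi((1-f)\alpha,\beta_1)$ be concentrated on $\G_u$, and set $G:=\{0<f<1\}$. We claim that $\pi_0\lfloor(G\times X)$ is concentrated on the diagonal. This will prove the lemma, since $f\alpha\lfloor G\leq\beta_0$ is then concentrated on $B$.

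If the claim fails, there is $\delta\in(0,1)$ such that the restriction $\pi$ of $\pi_0$ to the set $\{(x,y);\,f(x)\in[\delta,1-\delta],\ x\neq y\}$ is not zero. Apply Proposition~\ref{rearrange} to $\pi$, and let $\theta_1$ and $\theta_2$ be the $x$-marginal and the $z$-marginal of $\theta$. We have $\theta_2\leq\alpha\lfloor\{f\leq1-\delta\}$, hence $\delta\theta_2\leq(1-f)\alpha$. Disintegrate $\pi_1$ with respect to its first marginal, with conditional probabilities $\pi_{1,z}$, and set
\[
\Theta(dx,dz,dy,dy_1):=\delta\,\theta(dx,dz,dy)\,\pi_{1,z}(dy_1).
\]
This measure is concentrated on the quadruples with $x\prec z$, $z\preceq y$ and $z\preceq y_1$. Its two-variable marginals satisfy $\Theta_{x,y}\leq\pi'$ and $\Theta_{z,y_1}\leq\pi_1$. Therefore
\[
\tilde\pi_0:=\pi_0-\pi+\pi'-\Theta_{x,y}+\Theta_{z,y},\qquad\tilde\pi_1:=\pi_1-\Theta_{z,y_1}+\Theta_{x,y_1}
\]
are nonnegative measures concentrated on $\G_u$, with second marginals $\beta_0$ and $\beta_1$. Their first marginals add up to $\alpha$. So the first marginal of $\tilde\pi_0$, which is $f\alpha-\delta\theta_1+\delta\theta_2$, equals $\tilde f\alpha$ for some $\tilde f\in\mathcal A$. But
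\[
\int u\tilde f\,d\alpha=\int uf\,d\alpha-\delta\int d(x,z)\,d\theta<\int uf\,d\alpha,
\]
which contradicts the minimality of $f$.
\end{proof}

Applying the lemma a second time, with the two pieces interchanged, removes the shared points altogether.

\begin{prop}\label{split}
Let $\alpha\leq\mu$, $\alpha\preceq\beta$, and let $B\subset X$ be a Borel set. There is a Borel set $A$ such that $\alpha\lfloor A\preceq\beta\lfloor B$ and $\alpha\lfloor(X\setminus A)\preceq\beta\lfloor(X\setminus B)$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{exchange} with $\beta_0:=\beta\lfloor B$ and $\beta_1:=\beta\lfloor(X\setminus B)$. Let $\pi_0$, $\pi_1$ be plans realizing \eqref{e:frac}, let $G:=\{0<f<1\}$, and let $\beta_i'$ be the second marginal of $\pi_i\lfloor(G\times X)$. Then
\[
\alpha\lfloor\{f=1\}\preceq\beta_0-\beta_0',\qquad\alpha\lfloor\{f=0\}\preceq\beta_1-\beta_1',\qquad\alpha\lfloor G\preceq\beta_1'+\beta_0'.
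\]
The measure $\beta_1'$ is concentrated on $X\setminus B$. By Lemma~\ref{exchange} again, there is $f'$ with $f'\alpha\lfloor G\preceq\beta_1'$ and $(1-f')\alpha\lfloor G\preceq\beta_0'$ such that $f'\in\{0,1\}$ at $\alpha$-almost every point of $G\cap B$. Since $\alpha(G\setminus B)=0$, this holds at $\alpha$-almost every point of $G$. The set $A:=\{f=1\}\cup(G\cap\{f'=0\})$ has the required properties.
\end{proof}

\section{Solvability of Monge's problem}\label{s:solution}

We now prove the characterization. Sufficiency follows by splitting along a countable base of the topology. For necessity we ask half of the mass on the initial points to stay in place.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Assume that $\mu(I(v))=0$ for all $v\in\Lip(X)$, so that $\mu$ vanishes on thin sets by Lemma~\ref{thin}. Let $\nu\in\p_1(X)$ and choose $u$ with $\mu\preceq_u\nu$. Let $(O_k)_{k\geq1}$ be a countable base of open sets. The map $\Psi:X\to\{0,1\}^\N$, $\Psi(y):=(\1_{O_k}(y))_k$, is Borel and injective, so it has a Borel left inverse $\Psi^{-1}$. For a finite binary word $s$, let $B_s$ be the set of $y$ such that $\Psi(y)$ begins with $s$.

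By induction on the length of $s$, Proposition~\ref{split} provides Borel sets $A_s$ such that $A_\emptyset=X$, $A_s$ is the disjoint union of $A_{s0}$ and $A_{s1}$, and
\[
\mu\lfloor A_s\preceq\nu\lfloor B_s.
\]
Let $\Phi:X\to\{0,1\}^\N$ be the Borel map such that $\Phi(x)$ begins with $s$ if and only if $x\in A_s$. Adding up plans over the words of length $k$, we get $\pi_k\in\Pi(\mu,\nu)$ concentrated on $\G_u$ and on $\bigcup_{|s|=m}A_s\times B_s$ for every $m\leq k$. Let $\pi$ be a weak limit point of $(\pi_k)$. It is concentrated on the closed set $\G_u$, hence optimal. By \eqref{e:rect} it is concentrated on $\bigcup_{|s|=m}A_s\times B_s$ for every $m$, that is, on $\{\Phi(x)=\Psi(y)\}$. Thus $\pi$ is induced by the map $T:=\Psi^{-1}\circ\Phi$, and $\mu$ is a Monge source.

Conversely, assume that $\mu(I(u))>0$ for some $u\in\Lip(X)$. By the Jankov--von Neumann selection theorem and Lusin's theorem, there are a compact set $E\subset I(u)$ with $\mu(E)>0$ and a continuous map $S:E\to X$ with $x\prec S(x)$ for all $x\in E$. Set
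\[
\nu:=\mu-\tfrac12\,\mu\lfloor E+\tfrac12\,S_\sharp(\mu\lfloor E).
\]
Then $\nu\in\p_1(X)$ and $\mu\preceq\nu$. No point $S(x)$ belongs to $I(u)$, so $\nu\lfloor E=\frac12\mu\lfloor E$. Suppose that $T_\sharp\mu=\nu$ and that $T$ has cost $W_1(\mu,\nu)$. By Theorem~\ref{duality}(i), $x\preceq T(x)$ for $\mu$-almost every $x$. For such $x$, the condition $T(x)\in E$ forces $T(x)=x$, because a point of $E$ is the successor of no point. Hence $\nu\lfloor E=\mu\lfloor F$, where $F:=\{x\in E;\,T(x)=x\}$. This gives $\1_F=\frac12$ almost everywhere on $E$, which is absurd.
\end{proof}

\section{Size of thin sets in normed spaces}\label{s:norms}

In this section $X=\R^n$, $n\geq2$, and $d(x,y)=\|x-y\|$ for some norm. The Euclidean norm is denoted by $|\cdot|$, and balls and tubes are Euclidean. We first bound thin sets from above. No smoothness or strict convexity of the norm is needed.

\begin{prop}\label{cover}
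Every thin set is a countable union of compact sets $E'$ with $\T(E')<\infty$.
\end{prop}

\begin{proof}
Let $E$ be thin for $u$. For $x_0\neq y_0$ in $\mathbb Q^n$ and rational $r$ with $0<r\leq|x_0-y_0|/10$, the set
\begin{equation}\label{e:piece}
E':=\{x\in E\cap\overline B(x_0,r);\ x\prec y\text{ for some }y\in\overline B(y_0,r)\}
\end{equation}
is compact, and these sets cover $E$. We prove that $\T(E')<\infty$. After a Euclidean similarity, which only changes the norm, we may assume that $x_0=0$, $y_0=e_n$ and $r\leq1/10$.

Fix $\ell>0$. No two distinct points of $E'$ are comparable. By compactness there is $\e>0$ such that
\begin{equation}\label{e:gap}
u(x)-u(x')<\|x-x'\|-2\e\qquad\text{for all }x,x'\in E'\text{ with }|x-x'|\geq\ell.
\end{equation}
Let $\{y^1,\dots,y^q\}\subset\overline B(y_0,r)$ be $\e$-dense in this ball for the norm $\|\cdot\|$, and set
\[
u_\e(z):=\min_j\big(\|z-y^j\|+u(y^j)\big).
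\]
Then $u\leq u_\e$ everywhere and $u_\e\leq u+2\e$ on $E'$. Let $j(z)$ be the smallest index attaining the minimum. If $z$ lies on the segment $[x,y^{j(x)}]$, then for every $j$
\[
\|x-y^j\|+u(y^j)\leq\|x-z\|+\|z-y^j\|+u(y^j),
\]
with equality for $j=j(x)$. So $j(x)$ is a minimizing index at $z$, and every minimizing index at $z$ is minimizing at $x$. It follows that
\begin{equation}\label{e:cone}
j(z)=j(x)\qquad\text{and}\qquad u_\e(x)=\|x-z\|+u_\e(z).
\end{equation}

For $x\in E'$ let $p(x)$ be the point at which $[x,y^{j(x)}]$ crosses the hyperplane $\{z_n=1/2\}$. It belongs to the disc $\Sigma:=\{z_n=1/2\}\cap\overline B(e_n/2,1/10)$. Suppose that $p(x)=p(x')$. By \eqref{e:cone} we have $j(x)=j(x')$, so $x$ and $x'$ lie on the same half-line issued from $y^{j(x)}$, say with $x'\in[x,y^{j(x)}]$. Using \eqref{e:cone} once more,
\[
u(x)-u(x')\geq u_\e(x)-2\e-u_\e(x')=\|x-x'\|-2\e,
\]
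and \eqref{e:gap} yields $|x-x'|<\ell$.

For $i\in\Z$ and $1\leq j\leq q$ set
\[
E_{ij}:=\{x\in E';\ j(x)=j,\ i\ell\leq x_n<(i+1)\ell\},\qquad P_{ij}:=p(E_{ij}).
\]
These sets are $\s$-compact, and only finitely many are nonempty. By the previous paragraph, each point of $\Sigma$ belongs to at most two of the sets $P_{ij}$. Hence $\sum_{i,j}\Leb^{n-1}(P_{ij})\leq2\Leb^{n-1}(\Sigma)$. We can therefore cover each $P_{ij}$ by countably many open $(n-1)$-dimensional balls, centered in $P_{ij}$ and of radii at most $\ell$, so that the sum of the $(n-1)$-th powers of all the radii is bounded by a constant $C_n$.

Consider one of the balls covering $P_{ij}$, with center $c$ and radius $\delta$, and a point $x\in E_{ij}$ such that $|p(x)-c|<\delta$. We have
\[
x=y^j+t\,(p(x)-y^j),\qquad0<t=\frac{y^j_n-x_n}{y^j_n-1/2}\leq3.
\]
So $x$ is at distance less than $3\delta$ from $y^j+t(c-y^j)$. The latter point lies on the line through $y^j$ and $c$, and in the slab $\{i\ell\leq z_n\leq(i+1)\ell\}$. This line meets the slab in a segment of length at most $2\ell$. Thus all such points $x$ lie in one tube of radius $3\delta$ and diameter at most $8\ell$. We conclude that $\T_{8\ell}(E')\leq3^{n-1}C_n$ for every $\ell>0$.
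\end{proof}

In the other direction, small sets contain thin sets of positive measure.

\begin{lem}\label{graph}
Let $\mu(E)>0$ for some Borel set $E$ with $\Ha^{n-1}(E)<\infty$. Then there are a unit vector $e$ and a compact set $E_0\subset E$ with $\mu(E_0)>0$ which meets each line parallel to $e$ at most once.
\end{lem}

\begin{proof}
We may assume that $E$ is compact. For $x\in E$, $e\in\mathbb S^{n-1}$ and $k\geq1$, let $N_k(x,e)$ be the number of $t$ with $|t|\geq1/k$ and $x+te\in E$. The sets $\{N_k\geq m\}$ are $\s$-compact, so $N_k$ is Borel. The radial projection from $x$ is Lipschitz outside $B(x,1/k)$. By Eilenberg's inequality \cite[2.10.25]{federer},
\[
\int_{\mathbb S^{n-1}}N_k(x,e)\,d\Ha^{n-1}(e)\leq Ck^{n-1}\Ha^{n-1}(E)<\infty.
\]
By Fubini's theorem there are $e$ and a compact set $E_1\subset E$ with $\mu(E_1)>0$ such that $N_k(x,e)<\infty$ for all $x\in E_1$ and all $k$. For $x\in E_1$, the only possible accumulation point of $E\cap(x+\R e)$ is then $x$. If the line contains two points of $E_1$, there is no accumulation point at all. So each line parallel to $e$ meets $E_1$ in a finite set, and the Borel sets
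\[
F_k:=\{x\in E_1;\ x+te\notin E_1\text{ for }0<|t|\leq1/k\}
\]
cover $E_1$. We take for $E_0$ a compact subset of some $F_k$ with positive measure and diameter at most $1/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The first assertion of (i) follows from Theorem~\ref{thmA}, Lemma~\ref{thin} and Proposition~\ref{cover}. The second follows from the inequality $\mu(E)\leq\omega(\ell)\,\T_\ell(E)$, letting $\ell\downarrow0$.

For (ii), suppose that $\mu$ charges a set of finite $\Ha^{n-1}$-measure, and let $e$, $E_0$ be given by Lemma~\ref{graph}. Let $\xi$ be a linear form of dual norm $1$ with $\xi(e)=\|e\|$, and let $u:=-\xi$. By strict convexity, $x\preceq_uy$ if and only if $y-x\in[0,\infty)e$. Hence $E_0$ is thin, and $\mu$ is not a Monge source.
\end{proof}

\begin{rem}
If $\mu$ has compact support, the failure in (ii) also occurs for a target whose support is disjoint from that of $\mu$. Let $\nu$ be the average of the translates of $\mu$ by $te$, $t\in[t_0,t_0+1]$, with $t_0$ large. Then $\mu\preceq_u\nu$, so a map $T$ of cost $W_1(\mu,\nu)$ would move almost every point parallel to $e$. By Lusin's theorem it would send a part of $E_0$ of positive measure onto a compact set meeting each line parallel to $e$ at most once. Such a set is $\nu$-null by Fubini's theorem, a contradiction.
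\end{rem}

\section{Gaussian multiplicative chaos}\label{s:gmc}

We prove Theorem~\ref{thmC} by checking the two conditions of Theorem~\ref{thmB}. They only involve null sets, so we may replace $h$ by a field with convenient independence properties.

\subsection{Reduction to a model field}
Let $k\in C_c^\infty(\R^n)$ be radial, positive definite and supported in the unit ball, with $k(0)=1$. Let $Y_j$, $j\geq1$, be independent, smooth, centered Gaussian fields on $\R^n$ with
\[
\E\,Y_j(x)Y_j(y)=\int_{j-1}^jk(e^t(x-y))\,dt.
\]
Then $Y_j$ has the law of $Y_1(e^{j-1}\cdot)$, and the restrictions of $Y_{m+1}$ to sets at mutual distance at least $e^{-m}$ are independent. We set
\[
h_m:=Y_1+\dots+Y_m,\qquad\rho_m:=\exp(\g h_m-\g^2m/2),\qquad\F_m:=\s(Y_1,\dots,Y_m).
\]
For $\g<\sqrt{2n}$, the measures $\rho_m\,dx$ converge vaguely, almost surely, to the chaos $M$ of the field $h^*:=\sum_jY_j$, and $\E[M(A)\,|\,\F_m]=\int_A\rho_m\,dx$ for bounded Borel sets $A$. The same measure is obtained by mollifying $h^*$. For these facts see \cite{kahane}, \cite{shamov}, \cite{berestycki}.

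The covariance of $h^*$ is $-\log|x-y|+g^*(x-y)$, where $g^*(z)$ differs by a constant from the smooth function $\int_0^1(1-k(sz))\,ds/s$. By \cite[Theorem A]{jsw}, two Gaussian fields whose covariances differ by an element of $H^s_{\rm loc}(D\times D)$, $s>n$, can be coupled so that their difference is H\"older continuous on any given subdomain $D'$ with compact closure in $D$. We apply this to $h$ and $h^*$. Mollifying both fields shows that on $D'$
\[
M_\g=\exp\Big(\g(h-h^*)(x)-\frac{\g^2}2\big(g(x,x)-g^*(0)\big)\Big)M.
\]
So $M_\g$ and $M$ have the same null sets in $D'$, and it is enough to study $M$.

We shall use the Cameron--Martin formula in the following form. Weighting the probability by $\rho_m(x)$ shifts each $Y_j$, $j\leq m$, by the function $\g\,\E[Y_j(\cdot)Y_j(x)]$. In particular, under the weighted probability,
\begin{equation}\label{e:walk}
\log\rho_j(x)=\g S_j+\g^2j/2,\qquad j\leq m,
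\end{equation}
where $(S_j)$ is a random walk with standard Gaussian steps. In the rest of the section $Q$ is a closed cube of side $1$.

\subsection{The case $\g<\sqrt2$}
We discard the points where the density grows too fast, as in \cite{berestycki}, and then control the mass of all segments at once. This second step follows the scheme of Shmerkin and Suomala \cite{ss} for spatially independent martingales. For small $\g$, related uniform estimates for the Liouville measure were obtained by Falconer and Jin \cite{fj}.

Fix $b\in(\g^2/2,1)$ and set $a:=(1-b)/3$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For an integer $N\geq1$ set
\[
\s_m:=\rho_m\prod_{j=1}^m\chi\Big(\frac{\rho_j}{Ne^{bj}}\Big).
\]
Then
\begin{equation}\label{e:sigma}
\s_m\leq\rho_m,\qquad\s_m\leq2Ne^{bm},\qquad\E[\s_{m+1}(x)\,|\,\F_m]\leq\s_m(x).
\end{equation}

\begin{lem}\label{tubes}
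Almost surely there are $C,\ell_0>0$ such that, for every tube $V$ of radius $\delta$ and diameter $\ell\leq\ell_0$,
\[
\limsup_{m\to\infty}\int_{V\cap Q}\s_m\,dx\leq C\ell^a\delta^{n-1}.
\]
\end{lem}

\begin{proof}
For a segment $L\subset Q$ set $Z_m(L):=\int_L\s_m\,d\Ha^1$. We first fix $L$ and estimate one increment. Cut $L$ into consecutive pieces $L_i$ of length $e^{-m}$, the last one possibly shorter. The variables $\zeta_i:=Z_{m+1}(L_i)$ take values in $[0,H]$, where $H:=2Ne^{b(m+1)-m}$. Given $\F_m$, those with even index are independent, and so are those with odd index. For $0<\tau\leq1/2$, convexity gives
\[
\E[e^{2\tau\zeta_i/H}\,|\,\F_m]\leq1+(e^{2\tau}-1)\frac{\E[\zeta_i\,|\,\F_m]}H\leq\exp\Big(2\tau(1+2\tau)\frac{Z_m(L_i)}H\Big).
\]
Applying the Cauchy--Schwarz inequality to the even and odd sums, we get
\[
\E[e^{\tau Z_{m+1}(L)/H}\,|\,\F_m]\leq e^{\tau(1+2\tau)Z_m(L)/H}.
\]
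For large $m$ we take $\tau=e^{-am}$. Markov's inequality yields
\begin{equation}\label{e:step}
\PP\big(Z_{m+1}(L)>(1+2e^{-am})Z_m(L)+e^{-am}\big)\leq e^{-\tau^2/H}=\exp\Big(-\frac{e^{am}}{2Ne^b}\Big).
\end{equation}
Choose an $e^{-(n+4)m}$-dense subset of $Q$ with $O(e^{n(n+4)m})$ points. By the Borel--Cantelli lemma, almost surely, for all large $m$ the event in \eqref{e:step} occurs for no segment with endpoints in this subset.

To pass to all segments we need a crude bound on gradients. By scaling and stationarity, $\E\sup_Q|\nabla Y_j|=O(e^{(n+1)j})$. So almost surely $\sup_Q|\nabla Y_j|\leq Ce^{(n+2)j}$ for all $j$; from now on $C$ denotes finite random constants. When $\s_m$ is differentiated, every term contains the factor $\rho_m$ together with either $\chi$ or $\chi'$ evaluated at $\rho_m/(Ne^{bm})$. Since $t\chi'(t)$ is bounded, we obtain on $Q$
\[
|\nabla\s_m|\leq Ce^{bm}\sum_{j\leq m}|\nabla h_j|\leq Ce^{(n+3)m}.
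\]
Hence moving the endpoints of $L$ by at most $e^{-(n+4)m}$ changes $Z_m(L)$ and $Z_{m+1}(L)$ by at most $Ce^{-m}$. As $a<1$, there is almost surely $m_0$ such that
\begin{equation}\label{e:rec}
Z_{m+1}(L)\leq(1+2e^{-am})Z_m(L)+2e^{-am}
\end{equation}
for all $m\geq m_0$ and all segments $L\subset Q$.

Let $\ell\leq\ell_0:=e^{-m_0}$ and choose $m_1\geq m_0$ with $e^{-m_1-1}<\ell\leq e^{-m_1}$. If $L$ has length at most $\ell$, then $Z_{m_1}(L)\leq2N\ell^{1-b}$ by \eqref{e:sigma}. Iterating \eqref{e:rec}, we find for all $m\geq m_1$
\[
Z_m(L)\leq C(\ell^{1-b}+e^{-am_1})\leq C\ell^a.
\]
The lemma follows by integrating over the lines parallel to the axis of $V$.
\end{proof}

\begin{prop}\label{sub}
If $\g<\sqrt2$, then almost surely $M(E)=0$ for every compact set $E$ with $\T(E)<\infty$.
\end{prop}

\begin{proof}
It is enough to consider sets $E$ contained in the interior of $Q$. Set $\Delta_N:=\liminf_m\int_Q(\rho_m-\s_m)\,dx$, where $\s_m$ is defined with the parameter $N$. We have $\s_m(x)=\rho_m(x)$ unless $\rho_j(x)>Ne^{bj}$ for some $j\leq m$. By Fatou's lemma and \eqref{e:walk},
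\[
\E\Delta_N\leq\PP\big(\g S_j-(b-\g^2/2)j>\log N\text{ for some }j\geq1\big).
\]
This tends to $0$ as $N\to\infty$, because $b>\g^2/2$. Thus $\inf_N\Delta_N=0$ almost surely.

Fix a realization for which this holds, for which $\rho_m\,dx\to M$, and for which Lemma~\ref{tubes} holds for every $N$. Given $N$, choose a subsequence which realizes $\Delta_N$ and along which $\s_m\,dx$ converges vaguely in the interior of $Q$ to a measure $\s$. There $M-\s$ is a nonnegative measure of mass at most $\Delta_N$. Tubes are open, so Lemma~\ref{tubes} gives $\s(E)\leq C\ell^a\,\T_\ell(E)$ for all $\ell\leq\ell_0$. Hence $\s(E)=0$ and $M(E)\leq\Delta_N$. Since $N$ is arbitrary, $M(E)=0$.
\end{proof}

\subsection{The case $\g\geq\sqrt2$}
For $\g>\sqrt2$ the next statement follows from the value of the dimension. The proof below also covers $\g=\sqrt2$.

\begin{prop}\label{super}
If $\sqrt2\leq\g<\sqrt{2n}$, then almost surely $M$ is concentrated on an $\Ha^{n-1}$-null set.
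\end{prop}

\begin{proof}
Consider the probability measure $\tilde\PP(d\varpi,dx):=\PP(d\varpi)\,(M\lfloor Q)(dx)$ on pairs formed by a realization $\varpi$ and a point $x$. Under $\tilde\PP$, the point $x$ is uniform in $Q$ and, given $x$, the fields $Y_j$ are shifted as described before \eqref{e:walk}. Let $Q_m(x)$ be the cube of the grid of mesh $e^{-m}$ which contains $x$. Summing over the cubes of this grid which meet $Q$, we get
\begin{equation}\label{e:small}
\tilde\PP\Big(M(Q_m(x))\leq m^{-2}\int_{Q_m(x)}\rho_m\,dy\Big)=O(m^{-2}).
\end{equation}
Let $W_m$ be the mean value of $h_m(y)-h_m(x)$ over $y\in Q_m(x)$. By Jensen's inequality,
\[
\int_{Q_m(x)}\rho_m\,dy\geq e^{-nm}\rho_m(x)\,e^{\g W_m}.
\]
For $y\in Q_m(x)$, the quantity $m-\E\,h_m(x)h_m(y)=\int_0^m(1-k(e^t(x-y)))\,dt$ is bounded uniformly in $m$. Therefore, under $\tilde\PP$ and given $x$, the variable $W_m$ is Gaussian with uniformly bounded mean and variance. The probabilities $\tilde\PP(W_m\leq-m^{1/4})$ are thus summable, as are those in \eqref{e:small}.

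Since $\g^2/2\geq1$, formula \eqref{e:walk} gives $\rho_m(x)\geq e^{m+\g S_m}$. Almost surely $S_m\geq\sqrt m$ for infinitely many $m$. By the Borel--Cantelli lemma, $\tilde\PP$-almost surely there are infinitely many $m$ for which
\[
M(Q_m(x))\geq e^{-(n-1)m}\,m^{-2}\exp\big(\g(\sqrt m-m^{1/4})\big).
\]
Hence, almost surely, $\limsup_{r\downarrow0}r^{1-n}M(B(x,r))=\infty$ for $M$-almost every $x\in Q$. For any Radon measure, the set of points where this upper density is infinite is $\Ha^{n-1}$-null \cite[Theorem 6.9]{mattila}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Exhaust $D$ by countably many subdomains $D'$ with compact closure in $D$. By the reduction above, Propositions~\ref{sub} and \ref{super} hold with $M_\g$ in place of $M$. Assertions (i) and (ii) now follow from the corresponding parts of Theorem~\ref{thmB}.
\end{proof}

\section{Further remarks}\label{s:remarks}

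In a geodesic space the condition of Theorem~\ref{thmA} is local. Let $X$ be complete, separable and geodesic, and let $\mu\in\p_1(X)$. Assume that $\mu$-almost every point has a neighborhood isometric to an open subset of a finite-dimensional normed space, in which $\mu$ satisfies the hypothesis of Theorem~\ref{thmB}(i). Then $\mu$ is a Monge source. Indeed, let $E$ be thin for $u$ and let $B(x_0,2r)$ be a ball inside such a neighborhood. By moving along geodesics, each point of $E\cap\overline B(x_0,r)$ has a successor in $B(x_0,2r)$. The restriction of $u$ to this ball extends to a 1-Lipschitz function on the normed space. So $E\cap\overline B(x_0,r)$ is thin there, and it is $\mu$-null by Proposition~\ref{cover}. This applies, for instance, to locally finite Euclidean buildings and cube complexes, where geodesics branch, and to singular sources carried by the interiors of their maximal cells.

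Neither implication in Theorem~\ref{thmB} can be reversed. For (ii), the graph of a continuous function on a compact subset of $\R^{n-1}$ is thin for every strictly convex norm, by the proof of Theorem~\ref{thmB}. Such a graph can have Hausdorff dimension $n$. By Frostman's lemma it then carries, for each $s<n$, a probability measure which vanishes on all sets of dimension less than $s$.

For (i), let $\mu=(\Leb^1\lfloor[0,1])\otimes\lambda$ in the plane, where $\lambda$ is a probability measure without atoms carried by a compact Lebesgue-null set $F$. Covering with horizontal tubes shows that $\T([0,1]\times F)=0$. Nevertheless $\mu$ is a Monge source for every norm. To see this, let $E$ be thin. A point of $E$ with a successor on its own horizontal line is isolated from one side in the trace of $E$ on that line. These points form a $\mu$-null set by Fubini's theorem. The other points are covered by countably many sets \eqref{e:piece} for which $x_0$ and $y_0$ have heights differing by more than $4r$. The axes of the tubes constructed for such a set lie on lines meeting both balls, so they are uniformly transversal to the horizontal. Each of these tubes $V$, of radius $\delta$, satisfies $\mu(V)\leq C\delta\,\lambda(J)$ for an interval $J$ of length at most $\diam V$. Since $\lambda$ has no atoms, the sets \eqref{e:piece} in question are $\mu$-null.

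We do not know whether the thin sets of Euclidean space can be described, up to countable unions, by a covering condition alone.

\end{document}
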